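# Existence and Exact Value of the Diffusive Correction to Generalized Hydrodynamics in the Toda Lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** Generalized hydrodynamics (GHD) predicts that an interacting integrable system diffuses normally once its ballistic motion is subtracted, with an Onsager matrix given by a formula of De Nardis, Bernard and Doyon. We prove this for the Hamiltonian dynamics of the infinite Toda lattice, in thermal equilibrium at every temperature and pressure. The Green–Kubo integrals of all local charges converge, in the Cesàro sense, to the predicted values. Moreover, the space-time correlation functions agree with the linearized Navier–Stokes equation of GHD up to and including the diffusive order. The proof rests on a microscopic version of the height-field relation that solves the Euler equation of GHD. It holds up to total derivatives because, on the localized spectrum of the Lax matrix, the left and right Weyl solutions are parallel.

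## 1 Introduction

Generalized hydrodynamics [2, 3] describes integrable systems through a density $\rho(t,x,\lambda)$ of quasi-particles with spectral parameter $\lambda$. At the Euler scale it obeys
$$\partial_t\rho+\partial_x(v^{\rm eff}\rho)=0.$$
Hübner and Doyon [1] proved global existence and uniqueness for this equation, for a class of scattering shifts and initial states, by rewriting it as a relation between height fields. They suggested that such ideas should also apply to correlation functions and to the corrections beyond the Euler scale. We carry this out for a microscopic model.

The first correction is diffusive. Near equilibrium, the matrix $S(x,t)$ of correlations of the conserved densities is expected to obey
$$\partial_tS+\mathsf A\,\partial_xS=\tfrac12\,\mathfrak L\,\mathsf C^{-1}\partial_x^2S, \tag{1.1}$$
where $\mathsf A$ is the linearized Euler flow, $\mathsf C$ the static covariance and $\mathfrak L$ the Onsager matrix. Unlike $\mathsf A$ and $\mathsf C$, the matrix $\mathfrak L$ is dynamical, and even its finiteness is in question. In generic anharmonic chains it is expected to be infinite.

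De Nardis, Bernard and Doyon [4] obtained a formula for $\mathfrak L$ in integrable systems from a form factor expansion. A kinetic interpretation was given in [5]. The formula was later identified with the contribution of pairs of ballistic modes [6, 7]. Under clustering assumptions that contribution is a lower bound, and the difficulty is to show that nothing else contributes.

To our knowledge, diffusive GHD has been derived from Hamiltonian dynamics only for hard rods [8]. For the Toda lattice, Spohn developed the hydrodynamic theory [9]. Aggarwal proved an asymptotic scattering relation and the formula for the effective velocities [10]. Aggarwal and Nicoletti have treated fluctuations and the hydrodynamic limit [11], and quasi-particle diffusion is studied in [12]. The Onsager matrix measures what remains of the integrated currents after their leading, ballistic fluctuations are removed, and we are not aware of an earlier proof that it is finite.

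We prove the following for every thermal state of the Toda lattice.

- The Onsager matrix exists, is finite, and is given by the formula of [4].
- Correlation functions agree with (1.1) through first order in the gradient expansion.
- Every local charge other than the stretch has a strictly positive Onsager coefficient.

Several ingredients come from earlier work. The height-field relation is that of [1]. The conservation law of Section 5.1 is of the type introduced in [13]. The point splitting of Section 6.1 is Zamolodchikov's argument for the $T\bar T$ operator [14]. Replacing a current by a quadratic function of the densities is known in stochastic dynamics as a second-order Boltzmann–Gibbs principle [15]. The appendices reprove, in the form we need, localization by the method of Kunz and Souillard [16] and the static formulas of Spohn [9].

Section 2 states the results and Section 3 explains the mechanism informally. Section 4 sets up the function spaces. Section 5 proves the microscopic height-field relation, from which Section 6 deduces the main theorems. Section 7 gives consequences and Section 8 concludes.

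## 2 Setup and summary of the main results

### 2.1 The model and its hydrodynamic data

The Toda lattice is the system
$$\dot r_x=p_{x+1}-p_x,\qquad \dot p_x=a_{x-1}^2-a_x^2,\qquad a_x=e^{-r_x/2},\qquad x\in\mathbb Z .$$
In equilibrium the pairs $(r_x,p_x)$ are independent, with density proportional to $\exp(-p^2/2-e^{-r}-Pr)$. The parameter $P>0$ is arbitrary. Every thermal state takes this form after a scaling and a Galilean transformation. The equations define an almost surely global flow that preserves this measure and respects the lattice symmetries [17, 10].

The Lax matrix has entries $L_{xx}=p_x$ and $L_{x,x+1}=L_{x+1,x}=a_x$. They grow at most logarithmically, so $L$ is essentially self-adjoint. It obeys $\dot L=[B,L]$, where $B_{x+1,x}=-B_{x,x+1}=a_x/2$.

We write $F_x$ for the translate of an observable $F=F_0$. A *conservation law* is a pair $\alpha=(q,j)$ with $\dot q_x=j_x-j_{x+1}$. Let $\mathcal O$ be the space of smooth functions on $\mathbb R$ with polynomially bounded derivatives of all orders. For $g\in\mathcal O$, and for the stretch, we have the laws
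$$[g]=\big(g(L)_{00},\ a_{-1}g(L)_{-1,0}\big),\qquad [r]=\big(\tfrac12(r_{-1}+r_0),\ -\tfrac12(p_{-1}+p_0)\big).$$

The scattering shift is $T(\lambda,\mu)=2\log|\lambda-\mu|$, and $T$ also denotes the corresponding integral operator. The thermal occupation function $n$ is given by
$$\frac1{n(\lambda)}=\sqrt{2\pi}\int_0^\infty \frac{\exp\big(-P\tau+\frac12\lambda^2\tanh(\tau/2)\big)}{\sqrt{1-e^{-2\tau}}}\,d\tau . \tag{2.1}$$
The particle density, state density and effective velocity are
$$\rho=\partial_Pn,\qquad \rho_{\rm s}=\rho/n,\qquad v=-n'/\rho .$$
With $\nu=\mathbb E r_0$, they satisfy the usual equations of GHD,
$$\rho_{\rm s}=\nu+T\rho,\qquad \rho_{\rm s}v=\lambda+T(\rho v),\qquad \textstyle\int\rho=1. \tag{2.2}$$
The dressing operation and the dressed shift are defined by
$$g^{\rm dr}=g+T(ng^{\rm dr})+\text{const},\quad \textstyle\int ng^{\rm dr}=0,\qquad T^{\rm dr}(\lambda,\cdot)=T(\lambda,\cdot)^{\rm dr}-\rho_{\rm s}. \tag{2.3}$$
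These are the standard definitions for the shift $T+c$ in the limit $|c|\to\infty$. They are the ones appropriate to the lattice coordinate, in which each site carries exactly one eigenvalue.

The *normal mode* of $\phi\in\mathcal O$ is the law
$$(q^\phi,j^\phi)=[\phi-T(n\phi)]-\big(\textstyle\int n\phi\big)[r]. \tag{2.4}$$
Up to a constant density, $[g]+c[r]$ is the normal mode of $\phi=g^{\rm dr}-c\rho_{\rm s}$. We call it a *local charge* if $c$ is real and $g$ is a real polynomial. Stretch, momentum and energy are examples.

In this notation the prediction of [4] is
$$\mathfrak L(\phi,\chi)=\frac12\iint d\lambda\, d\mu\ \rho(\lambda)\rho(\mu)\,|v(\lambda)-v(\mu)|\,T^{\rm dr}(\lambda,\mu)^2\Big(\frac{\phi(\lambda)}{\rho_{\rm s}(\lambda)}-\frac{\phi(\mu)}{\rho_{\rm s}(\mu)}\Big)\Big(\frac{\chi(\lambda)}{\rho_{\rm s}(\lambda)}-\frac{\chi(\mu)}{\rho_{\rm s}(\mu)}\Big). \tag{2.5}$$

### 2.2 Main results

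Fix two local charges, with modes $\phi$ and $\chi$, and let $S(x,t)=\operatorname{Cov}(q^\phi_x(t),q_0^\chi)$.

**Theorem 1 (Onsager matrix).** *Let $D=\int\rho v^2\phi\chi$. As $t\to\infty$,*
$$\sum_x x^2S(x,t)=D\,t^2+\mathfrak L(\phi,\chi)\,t+o(t).$$
*Equivalently, the Green–Kubo formula holds in the form*
$$\lim_{t\to\infty}\int_{-t}^t\Big(1-\frac{|s|}t\Big)\Big(\sum_x\operatorname{Cov}(j^\phi_x(s),j_0^\chi)-D\Big)ds=\mathfrak L(\phi,\chi).$$

The Drude weight $D$ belongs to the Euler scale. The new content is the term of order $t$.

**Theorem 2 (Linearized Navier–Stokes equation).** *Let $\kappa\in\mathbb R$ and $\gamma>0$. As $\ell\to\infty$,*
$$\int_0^\infty d\tau\, e^{-\gamma\tau}\sum_xe^{-i\kappa x/\ell}S(x,\ell\tau)=\int\frac{\rho\,\phi\chi}{\gamma+i\kappa v}-\frac{\kappa^2}{2\ell}\,\mathfrak L\Big(\frac{\phi}{\gamma+i\kappa v},\frac{\chi}{\gamma+i\kappa v}\Big)+o(\ell^{-1}).$$

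Here $\mathfrak L$ is extended bilinearly. In normal modes, $\mathsf C$ is the scalar product of $L^2(\rho)$ and $\mathsf A$ is multiplication by $v$. The right-hand side is therefore the Fourier–Laplace transform of the solution of (1.1), expanded through order $1/\ell$.

## 3 Derivation of the height-field relation

This section is informal and is not used in the proofs.

The solution of [1] says that the height field of the particles of rapidity $\lambda$ is a function of their free coordinate. The free coordinate is itself a height field, that of the state density. The Jacobian of the two fields therefore vanishes:
$$j(\lambda)\,\rho_{\rm s}(\lambda)-\rho(\lambda)\,j_{\rm s}(\lambda)=0, \tag{3.1}$$
where $j$ and $j_{\rm s}$ are the currents of $\rho$ and $\rho_{\rm s}$.

We will show that (3.1) holds for the *microscopic* densities and currents, up to total derivatives of quasi-local observables. Expand it around equilibrium. The linear part is the current minus its Euler value. The only other part is quadratic, and has the antisymmetric form $j^\alpha q^\beta-q^\alpha j^\beta$.

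Such a product does not depend on the distance between its factors, up to a time derivative. We may thus average it over large distances, where both factors follow the linearized Euler equation. It then counts crossings of two ballistic modes. These occur at a rate proportional to $|v(\lambda)-v(\mu)|$, and their variance is (2.5). Since (3.1) is exactly quadratic, there are no further contributions.

## 4 Mathematical setup and dressing operation

### 4.1 Notations and spaces of observables

We write $\tilde F=F-\mathbb EF$ and $\langle\lambda\rangle=(1+\lambda^2)^{1/2}$. Covariances are bilinear. Let $F^{[l]}$ be the conditional expectation of $F$ given the sites $|x|\le l$. We call $F$ *quasi-local* if
$$\|F\|_{\rm ql}=\|F\|_{L^4}+\sum_{l\ge0}(1+l)^3\|F-F^{[l]}\|_{L^4}<\infty .$$
For a law we set $\|\alpha\|_{\rm ql}=\|q\|_{\rm ql}+\|j\|_{\rm ql}$.

Decompose $F$ into the pieces $F^{[l]}-F^{[l-1]}$. A joint cumulant of such pieces vanishes unless their supports form a connected set. Hence the cumulants of orders two, three and four of quasi-local observables are absolutely summable over relative positions. The sums are bounded by a constant times the product of the norms. For covariances this remains true with the weight $x^2$.

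For $k\in\mathbb R$ define the seminorm
$$\|F\|_k=\limsup_{N\to\infty}N^{-1/2}\Big\|\sum_{x=1}^Ne^{-ikx}\tilde F_x\Big\|_{L^2}.$$
It is invariant under time evolution, and it vanishes on constants and on $F_1-e^{ik}F$. Let $\mathcal H_k$ be the Hilbert space obtained by completing the polynomials in the $a_x,p_x$.

Polynomials are dense in $L^2$ of finitely many sites. Thus quasi-local observables, and products of two of them, define elements of $\mathcal H_k$, with
$$\langle F,G\rangle_k=\sum_xe^{-ikx}\operatorname{Cov}(F_x,\bar G),\qquad \|F\|_k\le C\|F\|_{\rm ql},\qquad\|FG\|_k\le C\|F\|_{\rm ql}\|G\|_{\rm ql}.$$

**Lemma 1 (Propagation).** *If $F$ is a polynomial, then $\|F(t)\|_{\rm ql}$ is locally bounded in $t$.*

*Proof.* Compare two equilibrium solutions whose initial data agree for $|x|\le l$ and are independent elsewhere. By stationarity and the equations of motion, $\sup_{|s|\le |t|}(a_x(s)+|p_x(s)|)$ has moments of all orders. Outside an event whose probability decays faster than any power of $l$, it is thus at most $\sqrt l$ for $|x|\le l+1$, in both solutions.

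The vector field is quadratic in $(a,p)$ and couples only nearest neighbours. Iterating the integral equations bounds the difference near the origin by $(C\sqrt l)^{l}/l!$. $\square$

It follows that time evolution is a strongly continuous unitary group $U_t$ on $\mathcal H_k$. We denote its generator by $\partial_t$.

The reflection $p_x\to p_{-x}$, $r_x\to r_{-1-x}$ preserves the measure and reverses time. It fixes the density $q$ and the centred current $J=\frac12(j_0+j_1)$ of each law in Section 2.1. For reflection-invariant quasi-local $F,G$ it gives
$$\langle U_tF,\bar G\rangle_k=\langle U_tG,\bar F\rangle_k,\qquad \langle F,G\rangle_k=\langle F,G\rangle_0+O(k^2). \tag{4.1}$$

### 4.2 Locality of spectral observables

Let $Q(x,y)\le1$ be the total variation of the spectral measure $g\mapsto g(L)_{xy}$.

**Lemma 2 (Localization).** *We have $\mathbb EQ(x,y)\le Ce^{-c|x-y|}$, for $L$ and uniformly for its restrictions to intervals. Almost surely $L$ has an orthonormal eigenbasis $\psi_i$ with simple eigenvalues $\lambda_i$, and $Q(x,y)=\sum_i|\psi_i(x)\psi_i(y)|$.*

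The proof is in Appendix A.

A superscript $\circ$ will indicate that the sites $|x|>l$ have been resampled, so that $\|F-F^{[l]}\|_{L^4}\le\|F-F^\circ\|_{L^4}$. We write $Y$ for any random variable with moments of all orders. We write $Y_l$ for any family whose $L^p$ norm decays exponentially in $l$, for each finite $p$. Splitting the sum that defines the norm shows that, for $M'\ge2M$,
$$|F|\le MY,\quad |F-F^\circ|\le M'Y_l\quad\Longrightarrow\quad\|F\|_{\rm ql}\le CM\log^4(M'/M). \tag{4.2}$$

**Lemma 3 (Spectral observables).** *Fix $x,y,m$. Simultaneously for all $g(\lambda)=(\lambda+i)^m\int e^{is\lambda}\hat g(ds)$,*
$$|g(L)_{xy}|\le Y\sup_\lambda\langle\lambda\rangle^{-m}|g(\lambda)|,\qquad |g(L)_{xy}-g(L^\circ)_{xy}|\le Y_l\int\langle s\rangle|\hat g|(ds).$$
*The resolvent $R=(z-L)^{-1}$ obeys $|R_{xy}-R^\circ_{xy}|\le Y_l/(\operatorname{Im}z)^2$. The same holds on half-lines.*

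*Proof.* The vector $(L-i)^m\delta_x$ has finite support and polynomial entries, so it is enough to treat $m=0$. The first bound is then clear. Duhamel's formula gives
$$|(e^{isL}-e^{isL^\circ})_{xy}|\le|s|\sum_{|u|\ge l}Q(x,u)\sum_{u'}|(L-L^\circ)_{uu'}|=|s|\,Y_l .$$
Integration in $s$ gives the other two bounds. $\square$

Put $e_s=(\lambda+i)^me^{is\lambda}$. By (4.2), $\|[e_s]\|_{\rm ql}\le C\log^4(2+|s|)$. Fourier expansion then shows that $[g]$ is quasi-local for every $g\in\mathcal O$.

Hölder's inequality gives $\|(L^N)_{xy}\|_{L^p}\le(C\sqrt{pN})^N$, so the Taylor series of $e_s(L)_{xy}$ converges in $\|\cdot\|_{\rm ql}$. Identities for polynomial $g$ therefore extend first to $e_s$ and then to $\mathcal O$. In particular, $\partial_tg(L)=[B,g(L)]$ holds entrywise.

Suppose that $b(\alpha,\beta)$ is bilinear in the densities and currents of two laws. For a kernel $A(\lambda,\mu)$, we define $b(A)$ by replacing $g(\lambda)h(\mu)$ with $A(\lambda,\mu)$ in the spectral integrals that make up $b([g],[h])$. Set
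$$\|A\|_{(m)}=\|(\lambda+i)^{-m}(\mu+i)^{-m}A\|_{H^{5/4}(\mathbb R^2)}.$$
Expand $A$ in the functions $e_s\otimes e_{s'}$. Since $5/4>1$, a bound on $b$ by $C\|\alpha\|_{\rm ql}\|\beta\|_{\rm ql}$ implies a bound on $b(A)$ by $C'\|A\|_{(m)}$.

### 4.3 Properties of the dressing operation

We use the following known facts. Let $L_N$ be the $N\times N$ Jacobi matrix with independent entries, where $p_x$ is standard normal and $a_x^2$ has the Gamma distribution of shape $Px/N$. Its eigenvalues have density proportional to
$$\prod_{i<j}|\lambda_i-\lambda_j|^{2P/N}\,e^{-\sum_i\lambda_i^2/2} \tag{4.3}$$
by [18]. For polynomial $g$ we have $(P/N)\,\mathbb E\operatorname{tr}g(L_N)\to\int ng$, where $1/n=\sqrt{2\pi}\,\Gamma(P)|D_{-P}(i\lambda)|^2$ and $D_{-P}$ is the parabolic cylinder function. This density solves
$$\log n=-\lambda^2/2+Tn-\log\big(\sqrt{2\pi}\,\Gamma(P)\big), \tag{4.4}$$
see [19, 9]. Mehler's formula turns the expression for $1/n$ into (2.1).

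**Lemma 4 (Dressing).** *Equations (2.2) hold, and $\rho_{\rm s},1/\rho_{\rm s},v\in\mathcal O$. Dressing is well defined, preserves $\mathcal O$, and is bounded on $L^2(\langle\lambda\rangle^m\rho)$ for all $m\ge0$. The kernel $T^{\rm dr}$ is symmetric, $T^{\rm dr}-T$ is continuous and polynomially bounded, and*
$$g^{\rm dr}=g+T^{\rm dr}(ng). \tag{4.5}$$

*Proof.* The derivatives of $\log n$ in $\lambda$ and $P$ are polynomials in $\lambda$ and in joint moments of $\tau$ and $\tanh(\tau/2)$ under the weight in (2.1). They are thus polynomially bounded. By (4.4), $n$ is a Schwartz function that depends smoothly on $P$. Differentiating (4.4) gives (2.2), because $\nu=-\Gamma'(P)/\Gamma(P)$. The function $\rho_{\rm s}$ is the mean of $\tau$, so it is positive. It tends to infinity with $|\lambda|$ by (2.2), so it is bounded below.

The operator $\phi\mapsto T(n\phi)$ is Hilbert–Schmidt on $L^2(n)$. Its quadratic form is nonpositive when $\int n\phi=0$, by positivity of the logarithmic energy. Hence (2.3) has a unique solution. The Cauchy–Schwarz inequality gives
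$$|g^{\rm dr}(\lambda)-g(\lambda)|\le C\log(2+|\lambda|)\,\|g\|_{L^2(n)}.$$
This proves the boundedness statements. Continuity of $T^{\rm dr}-T$ follows from that of $\lambda\mapsto T(\lambda,\cdot)\in L^2(n)$. Since $\partial_\lambda T$ is a multiple of the Hilbert transform, induction shows that $ng^{\rm dr}$ lies in every Sobolev space when $g\in\mathcal O$. Thus $g^{\rm dr}\in\mathcal O$.

Finally, the measure $M_\lambda=\delta_\lambda+nT^{\rm dr}(\lambda,\cdot)$ has total mass zero, and $T^{\rm dr}(\lambda,\cdot)=TM_\lambda+\text{const}$. Integrating against $M_\mu$ gives
$$T^{\rm dr}(\lambda,\mu)=\int M_\mu\,TM_\lambda-\int n\,T^{\rm dr}(\lambda,\cdot)\,T^{\rm dr}(\mu,\cdot),$$
which is symmetric. The same two properties of $M_\lambda$ show that the right-hand side of (4.5) solves (2.3). $\square$

**Lemma 5 (Statics [9]).** *For real $g,\phi,\chi\in\mathcal O$, the law $[g]$ has mean density $\int\rho g$ and mean current $\int\rho vg$. Moreover, $\langle q^\phi,q^\chi\rangle_0=\int\rho\phi\chi$.*

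The proof is in Appendix B.

## 5 The microscopic height-field relation

For two laws, define the antisymmetric product
$$W(\alpha,\beta)=J^\alpha q^\beta-q^\alpha J^\beta .$$
Let $\tilde W$ be the same expression with all four factors centred. For real $\phi\in\mathcal O$ we set
$$f=\phi/\rho_{\rm s},\qquad A_\eta(\lambda,\mu)=(f(\lambda)-f(\mu))\log|\lambda-\mu+i\eta|,$$
$$\hat\jmath^{\,\phi}=J^\phi-q^{v\phi},\qquad \mathcal W^\phi=\tilde W([f],[r])+\tilde W(A_0).$$
Thus $\hat\jmath^{\,\phi}$ is the current minus its Euler value.

**Theorem 3 (Microscopic height-field relation).** *For every $0<\eta\le1/2$ there are real observables $\Lambda,Z,E$ such that*
$$\hat\jmath^{\,\phi}+\mathcal W^\phi=-\dot\Lambda+Z_0-Z_1+E+\text{const},$$
$$\|\Lambda\|_{\rm ql}+\|Z\|_{\rm ql}\le C\log^5(2/\eta),\qquad\sup_k\|E\|_k\le C\eta^{1/4}.$$

The rest of this section proves the theorem.

### 5.1 Two forms of the state density

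Let $z=\lambda+i\eta$ with $\eta>0$. The microscopic state density and its current form the law
$$\sigma(z)=(q^\sigma,j^\sigma)=[r]+\big[\,2\log|z-\cdot|\,\big]+(0,\lambda).$$

Let $\psi^\pm$ be the solutions of $L\psi=z\psi$ that are square summable at $\pm\infty$, and put $m_x^\pm=a_{x-1}\psi^\pm_{x-1}/\psi^\pm_x$. In terms of half-line resolvents,
$$m_x^-=a_{x-1}^2(z-L_{<x})^{-1}_{x-1,x-1},\qquad m_x^+=z-p_x-a_x^2(z-L_{>x})^{-1}_{x+1,x+1}. \tag{5.1}$$
In particular, $\operatorname{Im}m^-<0$ and $\operatorname{Im}m^+\ge\eta$. The full resolvent satisfies
$$R_{xx}=\frac1{m_x^+-m_x^-},\qquad a_{x-1}R_{x-1,x}=m_x^-R_{xx}.$$
Both $m^+$ and $m^-$ solve
$$m_{x+1}(z-p_x-m_x)=a_x^2,\qquad \dot m_x=-a_{x-1}^2+(z-p_x)m_x-m_x^2. \tag{5.2}$$
The first equation is the eigenvalue equation. For the second, write $m_x^\pm=a_{x-1}R_{x-1,y}/R_{xy}$, with $y$ far to the left or right, and use $\dot R=BR-RB$. The term $RB$ rescales both entries equally and drops out.

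Define
$$q_x^*=\log|m_{x+1}^+/m_{x+1}^-|,\qquad j_x^*=\operatorname{Re}(m_x^+-m_x^-),\qquad \zeta_x=\frac{\partial_z(m_x^++m_x^-)}{m_x^+-m_x^-}.$$
The Schwarz–Pick lemma gives $|\partial_zm^\pm|\le|\operatorname{Im}m^\pm|/\eta$. Together with (5.1), this yields
$$|\zeta_x|\le\eta^{-1},\qquad |\zeta_x-(z-p_x)^{-1}|\le2(a_{x-1}^2+a_x^2)\,\eta^{-3}. \tag{5.3}$$
We may therefore set
$$\xi_x=\tfrac12r_{x-1}+\log|z-p_x|+\operatorname{Re}\int_{\lambda+i\infty}^z\Big(\zeta_x(z')-\frac1{z'-p_x}\Big)dz'.$$

**Lemma 6 (Change of gauge).** *We have $q_x^*=q_x^\sigma+\xi_{x+1}-\xi_x$ and $j_x^*=j_x^\sigma-\dot\xi_x$.*

*Proof.* Primes denote derivatives in $z$. Put $D_\pm=z-p_x-m_x^\pm$. Then $m_{x+1}^\pm=a_x^2/D_\pm$ and $D_--D_+=1/R_{xx}$. Hence
$$\zeta_{x+1}=-R_{xx}(D_+'+D_-')-\frac{D_+'}{D_+}+\frac{D_-'}{D_-}=\zeta_x-2R_{xx}+\partial_z\log\frac{m_{x+1}^+}{m_{x+1}^-}.$$
Next put $s=m_x^++m_x^-$ and $\Delta=m_x^+-m_x^-$. By (5.2),
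$$\dot\Delta=(z-p_x-s)\Delta,\qquad \dot s'=s+(z-p_x-s)s'-\Delta\Delta'.$$
Therefore
$$\dot\zeta_x=s/\Delta-\Delta'=1+2a_{x-1}R_{x-1,x}-\Delta'.$$
These are the $z$-derivatives of the holomorphic functions whose real parts appear in the lemma. As $\eta\to\infty$, the difference between the two sides of each claimed identity tends to zero, with the second identity read in time-integrated form. $\square$

Lemma 6 and the product rule give, for any law $\alpha=(q,j)$,
$$j_1q_0^*-q_0j_0^*=W(\alpha,\sigma)+\partial_t\big(q_0(\xi_0-\tfrac12q_0^\sigma)\big)+j_1\xi_1-j_0\xi_0 .$$
Let $q_x(d\lambda)$ and $j_x(d\lambda)$ be the spectral measures that define the laws $[g]$. Apply the identity to them at $z=\lambda+i\eta$, and integrate against $f(\lambda)$. Since $W$ is antisymmetric, we obtain
$$E^*=W([f],[r])+W(A_\eta)-(Lf(L))_{00}+\dot\Lambda+Z_1-Z_0, \tag{5.4}$$
where
$$E^*=\int f\,\big(q_0^*\,j_1(d\lambda)-j_0^*\,q_0(d\lambda)\big),\quad \Lambda=\int f\,(\xi_0-\tfrac12q_0^\sigma)\,q_0(d\lambda),\quad Z=\int f\,\xi_0\,j_0(d\lambda).$$
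The integrands belong to $\mathcal O$, so the product rule under the integral is justified by the Fourier expansion of Section 4.2.

### 5.2 Vanishing on the spectrum

**Lemma 7.** *For $\eta\le1/2$, we have $|E^*|\le Y\sqrt\eta$.*

*Proof.* Let $\psi$ be a normalized eigenvector with eigenvalue $\lambda$, and let $z=\lambda+i\eta$. Normalize $\psi_1^\pm=1$. Green's identity on the half-lines $x\ge1$ and $x\le0$ respectively gives
$$|m_1^\pm\psi(1)-a_0\psi(0)|=\eta\Big|\sum\psi_x^\pm\psi(x)\Big|,\qquad \eta\sum|\psi_x^\pm|^2=|\operatorname{Im}m_1^\pm|.$$
Hence $|m_1^\pm\psi(1)-a_0\psi(0)|\le(\eta|m_1^\pm|)^{1/2}$.

Let $\iota=|a_0\psi(0)\psi(1)|$ be the mass of $|j_1|$ at $\lambda$, and suppose that $\iota>0$. The ratios $\varrho_\pm=|m_1^\pm\psi(1)|/|a_0\psi(0)|$ satisfy
$$|\log\varrho_\pm|\le\frac{|\varrho_\pm-1|}{\sqrt{\varrho_\pm}}\le\sqrt{\eta/\iota}.$$
Since $q_0^*=\log(\varrho_+/\varrho_-)$, we get
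$$\iota\,|q_0^*|\le2\sqrt{\eta\iota}\le Y\sqrt\eta\,|\psi(0)|^{1/2}.$$

For the other term, use $|j_0^*|\le1/|R_{00}|$. The inequality $|\operatorname{Im}R_{00}|\ge\psi(0)^2/\eta$ gives $\psi(0)^2|j_0^*|\le\eta$. Equation (5.1) gives $\psi(0)^2|j_0^*|\le\psi(0)^2Y\langle\lambda\rangle/\eta$. Taking the geometric mean with weights $3/4$ and $1/4$,
$$\psi(0)^2|j_0^*|\le Y\langle\lambda\rangle\sqrt\eta\,|\psi(0)|^{1/2}.$$

It remains to sum over the spectrum. For every $m$ we have $\langle\lambda_i\rangle^m|\psi_i(0)|^{1/4}\le(\langle L\rangle^{8m})_{00}^{1/8}\le Y$. Also, by Hölder's inequality and Lemma 2,
$$\sum_i|\psi_i(0)|^{1/4}=\sum_y\sum_i|\psi_i(0)\psi_i(y)|^{1/4}|\psi_i(y)|^{7/4}\le\sum_yQ(0,y)^{1/4}\le Y.\qquad\square$$

### 5.3 Proof of Theorem 3

*Locality.* For $\eta\le1$, equations (5.1) and (5.3) give
$$|\xi_0|+|q_0^\sigma|\le Y\langle\lambda\rangle\log(2/\eta),\qquad |q_0^*|+|j_0^*|\le Y\langle\lambda\rangle/\eta .$$
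By Lemma 3, resampling changes $m_0^\pm$, $m_1^\pm$ and $R_{00}$ by at most $Y_l\eta^{-2}$, for all $\eta>0$ and uniformly in $\lambda$. It therefore changes $\zeta_0$ by at most $Y_l\eta^{-4}$. Moreover,
$$q_0^*=r_0+\log|m_1^+|+\log|z-p_0-m_0^-|,$$
and both arguments have imaginary part at least $\eta$. So for $\eta\le1$, each of $\xi_0,q_0^\sigma,q_0^*,j_0^*$ changes by at most $Y_l\eta^{-3}$.

These four functions are harmonic in $z$, so their first two $\lambda$-derivatives are at most $Y\langle\lambda\rangle\eta^{-3}$ for $\eta\le1/2$. Lemma 3 allows random $g$, and its Fourier integral is bounded by a weighted $H^2$ norm. It follows that $\Lambda,Z,E^*$ change by at most $Y_l\eta^{-3}$ under resampling. Now (4.2) gives the stated bounds on $\Lambda$ and $Z$. With Lemma 7, it also gives $\|E^*\|_{\rm ql}\le C\eta^{1/4}$.

*Removing $\eta$ from the kernel.* The function $h(u)=\frac u2\log(1+u^{-2})$ belongs to $H^{5/4}(\mathbb R)$, and
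$$A_\eta-A_0=\frac{f(\lambda)-f(\mu)}{\lambda-\mu}\ \eta\,h\Big(\frac{\lambda-\mu}\eta\Big).$$
For large $m$, scaling gives $\|A_\eta-A_0\|_{(m)}\le C\eta^{1/4}$. In particular, $\|A_0\|_{(m)}<\infty$. We set $E=E^*-W(A_\eta-A_0)$.

*Expansion around equilibrium.* Split each factor of $W$ into its mean and its centred part, using Lemma 5. The linear part of $W([f],[r])+W(A_0)-(Lf(L))_{00}$ is the current $J$ of
$$\big[f(\nu+T\rho)-T(\rho f)\big]-\big(\textstyle\int\rho f\big)[r],$$
minus the density of
$$\big[f(\lambda+T(\rho v))-T(\rho vf)\big]-\big(\textstyle\int\rho vf\big)[r].$$
By (2.2) and (2.4), this is $\hat\jmath^{\,\phi}$. The quadratic part is $\mathcal W^\phi$. Thus (5.4) is the asserted identity. $\square$

## 6 Existence and value of the Onsager matrix

Throughout this section $\kappa$ and $\gamma$ are fixed, $k=\kappa/\ell$, and $\ell\to\infty$. We set
$$\mathsf D=\gamma/\ell-\partial_t .$$
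This is a normal operator on $\mathcal H_k$, and $\|\mathsf D^{-1}\|\le\ell/\gamma$.

### 6.1 Bilocal observables

A *profile* is a compactly supported function $w$ that is smooth up to the origin on each half-line, with $w(0)=\frac12(w(0^+)+w(0^-))$. We write $w'$ for its derivative away from the origin. Define
$$[F,G;w]=\sum_{d\in\mathbb Z}w(d/\ell)\,\tilde F_0\,\tilde G_{-d}.$$

**Lemma 8 (Statics of pairs).** *Let $F,G,F',G',H$ be quasi-local.*

*(a) For any finitely supported sequence $c$, $\ \|\sum_dc_d\tilde F_0\tilde G_{-d}\|_k\le C\|F\|_{\rm ql}\|G\|_{\rm ql}(\sum_d|c_d|^2)^{1/2}$.*

*(b) For profiles $w_1,w_2$, the quantity $\ell^{-1}\langle[F,G;w_1],[F',G';w_2]\rangle_k$ converges to*
$$\langle F,F'\rangle_0\langle G,G'\rangle_0\int w_1\bar w_2+\langle G,F'\rangle_0\langle F,G'\rangle_0\int e^{i\kappa y}w_1(-y)\bar w_2(y)\,dy .$$

*(c) If $F,G,H$ and $w(0^\pm)$ are real, then $\operatorname{Im}\langle[F,G;w],H\rangle_k\to0$.*

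*Proof.* Expand $\langle\tilde F_0\tilde G_{-d},\tilde F'_0\tilde G'_{-d'}\rangle_k$ in cumulants. The two pairings are bounded by summable functions of $d-d'$ and of $d+d'$ respectively. The fourth cumulant is summable in $(d,d')$. Schur's test gives (a), and convergence of Riemann sums gives (b). The expression in (c) is an absolutely convergent sum of third cumulants, so dominated convergence applies. $\square$

For two laws put $W_d=\tilde j_0^\alpha\tilde q_{-d}^\beta-\tilde q_0^\alpha\tilde j_{1-d}^\beta$. The conservation equations give, in $\mathcal H_k$,
$$\partial_t(\tilde q_0^\alpha\tilde q_{-d}^\beta)=W_d-W_{d+1}+(1-e^{ik})\,\tilde j_0^\alpha\tilde q_{-d-1}^\beta .$$
Also, $\frac12(W_0+W_1)$ differs from $\tilde W(\alpha,\beta)$ by a lattice gradient. Summation by parts and Lemma 8(a) yield
$$\partial_t[q^\alpha,q^\beta;w]=\big(w(0^+)-w(0^-)\big)\tilde W(\alpha,\beta)+\frac1\ell[J^\alpha,q^\beta;w'-i\kappa w]-\frac1\ell[q^\alpha,J^\beta;w'], \tag{6.1}$$
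up to an error of norm at most $C_w\ell^{-1}\|\alpha\|_{\rm ql}\|\beta\|_{\rm ql}$.

Fix a real profile $w_0$ with $w_0(0^\pm)=\mp\frac12$. By (6.1), the observable $u=[q^\alpha,q^\beta;w_0]$ satisfies
$$\ell^{-1/2}\|u\|_k+\ell^{1/2}\|\mathsf Du-\tilde W(\alpha,\beta)\|_k\le C\|\alpha\|_{\rm ql}\|\beta\|_{\rm ql}. \tag{6.2}$$
This estimate, and Lemma 8(c), extend to real kernels as in Section 4.2.

### 6.2 Replacing currents by their Euler values

Theorem 3 with $\eta=\ell^{-4}$ gives, in $\mathcal H_k$,
$$\hat\jmath^{\,\phi}=\mathsf D\Lambda-\mathcal W^\phi+O(\ell^{-1}\log^5\ell),\qquad\|\Lambda\|_{\rm ql}\le C\log^5\ell. \tag{6.3}$$

**Lemma 9 (Replacement).** *Let $\phi,\chi\in\mathcal O$ be real. Then $\langle\hat\jmath^{\,\phi},q^\chi\rangle_0=0$. For every prof$w$ and every $\delta>0$, there is a family $u$ with $\|u\|_k=O(\ell^{-1/2})$ and*
$$\limsup_{\ell\to\infty}\ \ell^{1/2}\,\big\|\ell^{-1}[\hat\jmath^{\,\phi},q^\chi;w]-\mathsf Du\big\|_k\le\delta .$$
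*The same holds with the two factors interchanged.*

*Proof.* Use (6.2) and (6.3) with $\kappa=0$. They show that $\hat\jmath^{\,\phi}$ lies in the closure of the range of $\partial_t$ in $\mathcal H_0$. It is therefore orthogonal to the conserved densities, and its time averages tend to zero.

Choose a polynomial $F$ close to $\hat\jmath^{\,\phi}$ in $\mathcal H_0$, and put
$$G=-\int_0^{t_0}(1-s/t_0)F(s)\,ds,\qquad\text{so that}\qquad \dot G=F-\frac1{t_0}\int_0^{t_0}F(s)\,ds.$$
Both observables are quasi-local by Lemma 1. By the choice of $F$ and $t_0$, we can make $\|\hat\jmath^{\,\phi}-\dot G\|_0$ as small as we like.

For $u=-\ell^{-1}[G,q^\chi;w]$, the difference to be estimated is
$$\ell^{-1}[\hat\jmath^{\,\phi}-\dot G,q^\chi;w]-\ell^{-1}[G,\dot q^\chi;w]+\gamma\ell^{-2}[G,q^\chi;w].$$
Since $\|\dot q^\chi\|_0=0$, Lemma 8(b) completes the proof. $\square$

### 6.3 The memory kernel

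**Theorem 4 (Memory kernel).** *For real $\phi,\chi\in\mathcal O$,*
$$\lim_{\ell\to\infty}\langle\mathsf D^{-1}\hat\jmath^{\,\phi},\hat\jmath^{\,\chi}\rangle_k=\tfrac12\mathfrak L(\phi,\chi).$$

*Proof.* We construct an approximate solution of $\mathsf Du=\mathcal W^\phi$. Write $\Delta v=v(\lambda)-v(\mu)$.

*The quadratic term in normal modes.* Passing to normal modes sends $[g]$ to $g^{\rm dr}$ and $[r]$ to $-\rho_{\rm s}$. Only the antisymmetric part of a kernel contributes to $\tilde W$, and $A_0$ is the antisymmetric part of $f(\lambda)T(\lambda,\mu)$.

Transforming the second factor in $\mathcal W^\phi$ therefore gives $f(\lambda)T^{\rm dr}(\lambda,\mu)$, by (2.3). By (4.5), transforming the first factor adds
$$\int T^{\rm dr}(\lambda,\lambda')\,n(\lambda')f(\lambda')\,T^{\rm dr}(\lambda',\mu)\,d\lambda',$$
which is symmetric. So the antisymmetric kernel of $\mathcal W^\phi$ in normal modes is
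$$\Theta_*=\tfrac12(f(\lambda)-f(\mu))\,T^{\rm dr}(\lambda,\mu),\qquad\text{and}\qquad\iint\rho\rho\,|\Delta v|\,\Theta_*^2=\tfrac12\mathfrak L(\phi,\phi). \tag{6.4}$$

Now approximate $A_0$ in $\|\cdot\|_{(m)}$ by a finite sum $A$ of products of real functions in $C_c^\infty$. Then $\tilde W([f],[r])+\tilde W(A)$ is a finite sum of products $\tilde W$ of normal modes. We denote it by $\mathcal W_\Theta$, where $\Theta=\sum_i\phi_i\otimes\chi_i$ is its real antisymmetric kernel. By Lemma 4, $\Theta\to\Theta_*$ in every polynomially weighted $L^2(\rho\otimes\rho)$ as $A\to A_0$.

*The two-body equation.* Let $\mathcal D$ be the span of the functions $\phi_1(\lambda)\phi_2(\mu)w(y)$, with $\phi_1,\phi_2\in\mathcal O$ and $w$ a profile. Give it the scalar product of $L^2(\rho\otimes\rho\otimes dy)$. Define a linear map by $I(\phi_1\otimes\phi_2\otimes w)=[q^{\phi_1},q^{\phi_2};w]$. Lemmas 5 and 8 give
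$$\ell^{-1}\|I\Phi\|_k^2\to\langle(1+\mathsf X)\Phi,\Phi\rangle,\qquad \mathsf X\Phi(\lambda,\mu,y)=e^{i\kappa y}\Phi(\mu,\lambda,-y). \tag{6.5}$$

Suppose that $\Phi\in\mathcal D$ has the jump $\Phi(0^+)-\Phi(0^-)=-\Theta$. Combine (6.1) with Lemma 9. After adding to $I\Phi$ a corrector of norm $O(\ell^{-1/2})$, we obtain $u$ such that
$$\mathsf Du=\mathcal W_\Theta+\ell^{-1}I\big((\gamma+i\kappa v(\lambda)-\Delta v\,\partial_y)\Phi\big), \tag{6.6}$$
up to an error that is an arbitrarily small multiple of $\ell^{-1/2}$. The derivative is taken away from $y=0$.

The differential expression in (6.6) annihilates
$$\Psi(\lambda,\mu,y)=\operatorname{sgn}(\Delta v)\,\Theta(\lambda,\mu)\,e^{(\gamma+i\kappa v(\lambda))y/\Delta v}\,\mathbf 1_{\{y\Delta v<0\}}.$$
This function has the jump $-\Theta$, and its one-sided limits at $y=0$ are real. Here $\Delta v\ne0$ almost everywhere, because $v$ is real analytic and nonconstant. Direct computation gives
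$$\mathsf X\Psi=\Psi,\qquad 2\gamma\|\Psi\|^2=\iint\rho\rho\,|\Delta v|\,\Theta^2. \tag{6.7}$$

We can approximate $\Psi$ by elements $\Phi\in\mathcal D$ with the same jump and with real one-sided limits, in the norm
$$\|\Phi\|+\|v(\lambda)\Phi\|+\|\Delta v\,\partial_y\Phi\|.$$
To see this, note that $\Psi-\Theta\otimes w_0$ has no jump, and that its imaginary part vanishes at $y=0$. Truncate it to a compact set of $(\lambda,\mu)$ on which $\Delta v\neq0$. It then belongs to $L^2(\mathbb R^2;H^1(\mathbb R))$, where smooth compactly supported products span a dense subspace. For the imaginary part, use products that vanish at $y=0$.

*Conclusion.* Treat the small remainder $\tilde W(A_0-A)$ by (6.2), and insert the result into (6.3). By (6.4)–(6.7), for every $\delta>0$ we obtain a family $u$ such that, for large $\ell$,
$$\|\hat\jmath^{\,\phi}-\mathsf Du\|_k\le\delta\ell^{-1/2},\qquad \Big|\frac\gamma\ell\|u\|_k^2-\frac12\mathfrak L(\phi,\phi)\Big|\le\delta,\qquad \operatorname{Im}\langle u,\hat\jmath^{\,\chi}\rangle_k\to0 .$$
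For the last property, recall that $u$ consists of $\Lambda$, bilocal terms and correctors. The contribution of $\Lambda$ is $O(|k|\log^5\ell)$, because $\Lambda$ is real. Lemma 8(c) covers the bilocal terms, and the correctors tend to zero.

The first inequality gives $\|\mathsf D^{-1}\hat\jmath^{\,\phi}-u\|_k\le\delta\sqrt\ell/\gamma$. Since $\delta$ is arbitrary,
$$\operatorname{Re}\langle\mathsf D^{-1}\hat\jmath^{\,\phi},\hat\jmath^{\,\phi}\rangle_k=\frac\gamma\ell\|\mathsf D^{-1}\hat\jmath^{\,\phi}\|_k^2\to\frac12\mathfrak L(\phi,\phi).$$
By normality, $\|(\mathsf D^*)^{-1}\hat\jmath^{\,\chi}\|_k=O(\sqrt\ell)$. Therefore
$$\langle\mathsf D^{-1}\hat\jmath^{\,\phi},\hat\jmath^{\,\chi}\rangle_k=\langle u,\hat\jmath^{\,\chi}\rangle_k+O(\delta),$$
so the imaginary part tends to zero. The left-hand side is symmetric in $(\phi,\chi)$ by (4.1). Polarization completes the proof. $\square$

### 6.4 Proofs of the main theorems

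*Proof of Theorem 1.* By (4.1) and polarization we may take $\chi=\phi$. Let $h_x=\int_0^tj_x^\phi(s)\,ds$, so that $q_x^\phi(t)-q_x^\phi=h_x-h_{x+1}$. Take covariances and sum by parts, as Lemma 1 permits. This gives
$$\sum_xx^2\big(S(x,t)-S(x,0)\big)=\|h\|_0^2=Dt^2+\Big\|\int_0^tU_s\hat\jmath^{\,\phi}\,ds\Big\|_0^2 .$$
The second equality uses Lemmas 5 and 9. The last term is $t$ times the Green–Kubo integral in the theorem.

Let $M$ be the spectral measure of $\hat\jmath^{\,\phi}$ in $\mathcal H_0$, which is even. Define $M_t(B)=tM(B/t)$. Theorem 4 with $\kappa=0$ states that
$$\int\frac{\gamma\,M_t(d\omega)}{\gamma^2+\omega^2}\to\frac12\mathfrak L(\phi,\phi)\qquad\text{for every }\gamma>0 .$$
The functions $(1+\omega^2)/(\gamma^2+\omega^2)$ span a dense subspace of the even continuous functions on $[-\infty,\infty]$. Hence $M_t(d\omega)/(1+\omega^2)$ converges weakly to $\mathfrak L(\phi,\phi)\,d\omega/(2\pi(1+\omega^2))$. It follows that
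$$\frac1t\Big\|\int_0^tU_s\hat\jmath^{\,\phi}\,ds\Big\|_0^2=\int\frac{4\sin^2(\omega/2)}{\omega^2}\,M_t(d\omega)\to\mathfrak L(\phi,\phi).\qquad\square$$

*Proof of Theorem 2.* Use the bilinear pairing $(F,G)=\langle F,\bar G\rangle_k$. Put $\phi_\gamma=\phi/(\gamma+i\kappa v)\in\mathcal O$, and define $\chi_\gamma$ likewise. In $\mathcal H_k$ the conservation equation reads $\dot q=-2i\tan(k/2)J$. Thus
$$\ell^{-1}\mathsf D^{-1}q^\phi=q^{\phi_\gamma}-i\kappa\,\ell^{-1}\mathsf D^{-1}\hat\jmath^{\,\phi_\gamma}+O(\ell^{-2}).$$
Pair this with $q^\chi$, move $\mathsf D^{-1}$ onto $q^\chi$ by (4.1), and apply the same formula to $\chi$. The result is
$$\ell^{-1}(\mathsf D^{-1}q^\phi,q^\chi)=(q^{\phi_\gamma},q^\chi)-i\kappa\,(q^{\chi_\gamma},\hat\jmath^{\,\phi_\gamma})-\frac{\kappa^2}\ell(\mathsf D^{-1}\hat\jmath^{\,\chi_\gamma},\hat\jmath^{\,\phi_\gamma})+O(\ell^{-2}).$$
The left-hand side is the transform in the theorem. By (4.1) and Lemmas 5 and 9, the first two terms on the right sum to $\int\rho\phi_\gamma\chi+O(\ell^{-2})$. Theorem 4, extended bilinearly, evaluates the third. $\square$

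## 7 Consequences

**Corollary 1 (Strict positivity).** *If $\phi$ is the mode of a local charge $[g]+c[r]$ with $g$ nonconstant, then $0<\mathfrak L(\phi,\phi)<\infty$.*

*Proof.* Finiteness follows from Lemma 4 and the rapid decay of $\rho$. Since $T^{\rm dr}-T$ is continuous, $T^{\rm dr}$ does not vanish in a neighbourhood of the diagonal. Also $\Delta v\ne0$ almost everywhere. So $\mathfrak L(\phi,\phi)=0$ forces $\phi/\rho_{\rm s}$ to be constant, and $g^{\rm dr}$ is then a multiple of $\rho_{\rm s}$. The constraint $\int ng^{\rm dr}=0$ gives $g^{\rm dr}=0$, so $g$ is constant. $\square$

In particular, the Onsager coefficients of momentum and energy are finite and positive. For momentum, (2.2) gives $\phi=\rho_{\rm s}v$. Its coefficient, which determines the viscosity of the lattice, is
$$\frac12\iint\rho(\lambda)\rho(\mu)\,|v(\lambda)-v(\mu)|^3\,T^{\rm dr}(\lambda,\mu)^2\,d\lambda\,d\mu .$$

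## 8 Conclusion

We have derived the diffusive correction of GHD, in linear response around thermal equilibrium, from the equations of motion of the Toda lattice. Theorem 3 explains why pairs of ballistic modes account for all of it: up to derivatives, the non-Eulerian part of each current is quadratic in the densities and currents.

The results do not give convergence of the Green–Kubo integral without Cesàro averaging, and Theorem 2 concerns times of order $\ell$ rather than $\ell^2$. Away from equilibrium, long-range correlations are predicted to change the form of the diffusive term [20]. Identity (5.4) holds along individual trajectories, so it may be useful for that problem. Finding its quantum counterpart, in particular for the Lieb–Liniger gas, remains open.

## Appendix A. Localization

We prove Lemma 2, following [16]. Consider first a finite interval containing $0$ and $y\ge1$. The moment bound of Section 4.2 gives $\mathbb E(\cosh L)_{00}\le C$. So the eigenvalues with $|\lambda|>y$ contribute at most $Ce^{-y/2}$ to $\mathbb EQ(0,y)$.

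Let $\varphi$ be the standard Gaussian density. We use $m_x=m_x^-(\lambda)$ and $u=\lambda-p_y-m_y^+(\lambda)$, defined by (5.1) for the interval. The quantity $u$ depends only on $a_y$ and on the sites to the right of $y$.

An eigenvalue with $\psi(y)\neq0$ solves $p_y=\lambda-m_y-u$, and $d\lambda/dp_y=\psi(y)^2$. Changing variables from $p_y$ to $\lambda$, the remaining contribution becomes
$$\int_{-y}^yd\lambda\ \mathbb E\Big[\varphi(\lambda-m_y-u)\prod_{x=0}^{y-1}\frac{a_x}{|\lambda-p_x-m_x|}\Big].$$
Given $m_0$ and $u$, the expectation equals $(\mathsf K^yh)(m_0)$, where $h=\varphi(\lambda-u-\cdot)$ and
$$\mathsf Kh(m)=(\mathsf G\,\mathbb E\mathsf V_ah)(\lambda-m),\qquad \mathsf V_ah(w)=\frac a{|w|}h(a^2/w).$$
Here $\mathsf G$ is convolution with $\varphi$, and $\mathsf V_a$ is unitary on $L^2(\mathbb R)$. Thus $\mathsf K$ is a contraction on $L^2$, and it is bounded from $L^2$ to $L^\infty$ uniformly in $\lambda$. Since $\mathsf G$ commutes with $m\mapsto\lambda-m$, we have $\|\mathsf K^2\|\le\mathbb E\|\mathsf G\mathsf V_a\mathsf G\|$.

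Each norm on the right is less than one. Otherwise there would be unit vectors $h_i$ such that the Fourier transforms of both $h_i$ and $\mathsf V_ah_i$ concentrate at zero. Both sequences would then tend to zero in $L^2[-a,a]$. This is impossible, because $\mathsf V_a$ exchanges that interval with its complement. The exponential decay follows.

Strong resolvent convergence and lower semicontinuity of the total variation extend the bound to infinite intervals. Since $\sum_yQ(x,y)<\infty$, the orbits $e^{isL}\delta_x$ are precompact, so the spectrum is pure point. The eigenvalues are simple because $L$ is in the limit-point case at both ends. $\square$

## Appendix B. Static averages

We prove Lemma 5. By Section 4.2 it suffices to treat the stretch and the laws $[g]$ with polynomial $g$.

*Means.* Polynomial traces of $L_N$ are sums of local functions of independent entries, whose parameter varies slowly from $0$ to $P$. Their cumulants are therefore $O(N)$. Moreover,
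$$\int ng=\int_0^P\mathbb E_{P'}\,g(L)_{00}\,dP',$$
$$c(g,h):=\lim_{N\to\infty}\frac PN\operatorname{Cov}\big(\operatorname{tr}g(L_N),\operatorname{tr}h(L_N)\big)=\int_0^P\langle g(L)_{00},h(L)_{00}\rangle_{0}\,dP',$$
where the last integrand is taken at pressure $P'$. The first identity gives the mean density.

Stationarity makes $\mathbb EW_d$ of Section 6.1 independent of $d$, and hence zero. Summing over $d$ gives $\langle j^\alpha,q^\beta\rangle_0=\langle q^\alpha,j^\beta\rangle_0$. For the current $j$ of $[g]$, Gaussian integration by parts then yields
$$\partial_P\mathbb Ej=-\langle j,r_0\rangle_0=\langle g(L)_{00},p_0\rangle_0=\int\rho g'.$$
The polynomial $j$ is divisible by $a_{-1}^2$, so $\mathbb Ej\to0$ as $P\to0$. Thus $\mathbb Ej=\int ng'=\int\rho vg$.

*Covariances of spectral charges.* Up to a constant, every polynomial can be written as
$$h=\theta'-\lambda\theta+2\int\frac{\theta(\lambda)-\theta(\mu)}{\lambda-\mu}\,n(\mu)\,d\mu$$
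with $\theta$ a polynomial. Integration by parts in (4.3) gives
$$\operatorname{Cov}\Big(\sum_i(\theta'-\lambda\theta)(\lambda_i)+\frac PN\sum_{i\ne j}\frac{\theta(\lambda_i)-\theta(\lambda_j)}{\lambda_i-\lambda_j},\ \sum_ig(\lambda_i)\Big)=-\mathbb E\sum_i(\theta g')(\lambda_i).$$
Third cumulants are $O(N)$, so we may linearize the double sum. This gives $c(h,g)=-\int n\theta g'$. By (4.4), $nh^{\rm dr}=(n\theta)'$, and hence $c(h,g)=\int g\,nh^{\rm dr}$.

The function $w=nh^{\rm dr}$ depends smoothly on $P$. Differentiating (2.3) gives
$$\partial_Pw/n-T\partial_Pw=\rho_{\rm s}h^{\rm dr}+\text{const}.$$
Integrating against $ng^{\rm dr}$, we find $\partial_Pc(h,g)=\int\rho g^{\rm dr}h^{\rm dr}$, as required.

*Covariances with the stretch.* Differentiating $\rho/n=\nu+T\rho$ gives
$$\partial_P\rho/n-T\partial_P\rho-\partial_P\nu=\rho_{\rm s}^2.$$
Integrate this against $n\phi$. The left-hand side becomes the $P$-derivative of the mean of the fixed observable $q^\phi$, which equals $-\langle q^\phi,r_0\rangle_0$. The right-hand side becomes $\int\rho\phi\rho_{\rm s}$. This is the claimed formula for the mode $-\rho_{\rm s}$. $\square$

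## References

1. F. Hübner, B. Doyon, *Existence and uniqueness of solutions to the generalized hydrodynamics equation*, arXiv preprint (November 2024).
2. O. A. Castro-Alvaredo, B. Doyon, T. Yoshimura, Phys. Rev. X 6, 041065 (2016).
3. B. Bertini, M. Collura, J. De Nardis, M. Fagotti, Phys. Rev. Lett. 117, 207201 (2016).
4. J. De Nardis, D. Bernard, B. Doyon, Phys. Rev. Lett. 121, 160603 (2018); SciPost Phys. 6, 049 (2019).
5. S. Gopalakrishnan, D. A. Huse, V. Khemani, R. Vasseur, Phys. Rev. B 98, 220303 (2018).
6. M. Medenjak, T. Yoshimura, *Diffusion from convection*, SciPost Phys. 9, 075 (2020).
7. B. Doyon, *Diffusion and superdiffusion from hydrodynamic projections*, arXiv:1912.01551.
8. H. Spohn, Ann. Phys. 141, 353 (1982); C. Boldrighini, Yu. M. Suhov, Commun. Math. Phys. 189, 577 (1997).
9. H. Spohn, J. Stat. Phys. 180, 4 (2020); J. Phys. A 53, 265004 (2020); Phys. Rev. E 101, 060103 (2020); *Hydrodynamic Scales of Integrable Many-Body Systems*, World Scientific (2024).
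10. A. Aggarwal, *Asymptotic scattering relation for the Toda lattice* and *Effective velocities in the Toda lattice*, arXiv preprints (2025).
11. A. Aggarwal, M. Nicoletti, *Fluctuations for the Toda lattice*, arXiv:2604.14346; *Hydrodynamic limit of the Toda lattice*, arXiv:2611.23805.
12. S. Chahal, A. Brollo, I. Mukherjee, A. Dhar, A. Kundu, H. Spohn, *Quasiparticle diffusion for the Toda fluid in equilibrium*, arXiv:2606.15131.
13. B. Harrop-Griffiths, R. Killip, M. Vişan, *Microscopic conservation laws for integrable lattice models*, Monatsh. Math. 196, 477 (2021).
14. A. B. Zamolodchikov, arXiv:hep-th/0401146.
15. P. Gonçalves, M. Jara, Arch. Ration. Mech. Anal. 212, 597 (2014).
16. H. Kunz, B. Souillard, Commun. Math. Phys. 78, 201 (1980).
17. O. E. Lanford, J. L. Lebowitz, E. H. Lieb, J. Stat. Phys. 16, 453 (1977).
18. I. Dumitriu, A. Edelman, J. Math. Phys. 43, 5830 (2002).
19. R. Allez, J.-P. Bouchaud, A. Guionnet, Phys. Rev. Lett. 109, 094102 (2012); T. K. Duy, T. Shirai, Electron. Commun. Probab. 20, no. 68 (2015).
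20. F. Hübner, L. Biagetti, J. De Nardis, B. Doyon, *Diffusive hydrodynamics from long-range correlations*, Phys. Rev. Lett. 134, 187101 (2025).
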